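\documentclass[aps,prb,onecolumn,notitlepage]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\I}{\mathcal I}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Quantum ergodic spreading of two interacting particles in random potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Simulations indicate that two interacting particles (TIP) in a disordered chain travel much farther than the single particle localization length $\xi_1$. We prove that this enhancement is unbounded, for the standard Anderson chain with disorder $W$ and a constant Hubbard interaction $U$. Take a sample of length $L\xi_1$ with arbitrary $L$, and let $W\to0$ with $W^{2-\gamma}\le|U|\le W^\gamma$, $\gamma>0$. A typical pair with total energy of order $U$ then spreads uniformly over the whole sample, on the time scale $\xi_1/|U|$. Its second moment reaches at least $L^2\xi_1^2/24$, even if it starts from a small fraction of one localization volume. The cause is a logarithmically divergent number of resonances between Fock states with total momentum near $\pi$.
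\end{abstract}

\maketitle

Anderson localization \cite{Anderson} is well understood for one particle on a chain. Any amount of uncorrelated disorder localizes every eigenstate \cite{KS}, and the localization length $\xi_1$ diverges in a known way as the disorder is lowered \cite{KM}. Much less is certain once particles interact.

At finite density interactions are predicted to restore transport \cite{Basko}, and nonlinear waves are seen to spread subdiffusively \cite{nonlinear}. Rigorous work on a fixed number of particles points the other way. It shows that localization persists when the disorder is strong or the interaction is sufficiently weak \cite{CS,AW09}.

Two interacting particles (TIP) are the simplest system in which delocalization can be sought. Dorokhov \cite{Dorokhov}, Shepelyansky \cite{Shep} and Imry \cite{Imry} argued that a pair propagates over a length $\xi_2\gg\xi_1$. A random phase assumption gives $\xi_2/\xi_1\sim U^2\xi_1$ \cite{Shep}. The existence and size of the effect were disputed \cite{RS,KKF}. Numerics at the band center found the parameter $|U|\xi_1$ instead \cite{vO}, and approximate momentum conservation was recognized to be essential \cite{JSS,PS}. Ivanchenko, Laptyeva and Flach \cite{ILF} followed wave packets far beyond $\xi_1$ for disorder $W\ge0.5$. They observed a second moment $m_2\sim t^{1/2}$ and attributed it to the excitation of many Fock states. Later computations \cite{Frahm,TAEF} reached $\xi_2\approx16\xi_1$, and Ref.~\onlinecite{TAEF} traced the effect to resonant groups of Fock states related by particle-hole symmetry. All of this is numerical or heuristic. We know of no proof that the enhancement in this model can exceed a fixed constant.

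Here we prove that it exceeds every constant. In a sample containing any prescribed number of localization lengths, at sufficiently weak disorder, the pair loses all memory of its position. We reduce the TIP dynamics near the band center to a random operator with Poisson levels and couplings that decay as the inverse momentum mismatch. Such couplings produce the logarithmic divergence of resonances found by Anderson and Levitov \cite{Anderson,Levitov}. We show that it empties each initial Fock state, and that this forces ergodicity in real space. The result concerns small $U$, and it does not determine the exponent of $m_2(t)$.

We consider two bosons on the sites $1,\dots,N-1$ of an open chain, with
\begin{equation}
H=\sum_j\Big[b_{j+1}^\dagger b_j+b_j^\dagger b_{j+1}+\epsilon_jb_j^\dagger b_j+\frac U2b_j^\dagger b_j^\dagger b_jb_j\Big].
\end{equation}
The $\epsilon_j$ are independent and uniform on $[-W/2,W/2]$, and $\xi_1=96/W^2$. The single particle Hamiltonian $h$ has eigenvectors $\psi_\alpha$ and eigenvalues $E_1>\dots>E_{N-1}$. A Fock state $s=(\alpha,\beta)$, $\alpha\le\beta$, is the symmetrized product of $\psi_\alpha$ and $\psi_\beta$, and $E_s=E_\alpha+E_\beta$.

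Fix $L,M>0$, $0<E_*<2$ and $0<\gamma<1$. Let $W\to0$ with
\begin{equation}\label{regime}
N=\lfloor L\xi_1\rfloor,\qquad W^{2-\gamma}\le|U|\le W^\gamma .
\end{equation}
The shell $\mathcal S$ consists of the Fock states with $|E_s|\le M|U|$ and $|E_\alpha|,|E_\beta|\le E_*$. Brackets $\langle\cdots\rangle$ denote the average over disorder and over $s\in\mathcal S$. A bar over a time-dependent quantity, or over an observable in the Heisenberg picture, denotes
\begin{equation}
\overline X=\frac1{t_*}\int_0^\infty e^{-t/t_*}X(t)\,dt,\qquad t_*=\frac{\tau N}{|U|}.
\end{equation}

\begin{theorem}
Let $\phi$ be a real, continuous, symmetric function on $[0,1]^2$, and let $O$ multiply the wave function $\varphi_{j,k}$ by $\phi(j/N,k/N)$. Then
\begin{equation}\label{main}
\lim_{\tau\to\infty}\limsup_{W\to0}\Big\langle\big\|\big(\overline O-\textstyle\iint\phi\big)|s\rangle\big\|^2\Big\rangle=0 .
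\end{equation}
With the same order of limits, the averaged survival probability $\big\langle\,\overline{|\langle s|e^{-iHt}|s\rangle|^2}\,\big\rangle$ tends to $0$ as $\tau\to\infty$ and to $1$ as $\tau\to0$.
\end{theorem}

Thus almost every state of the shell, stationary at $U=0$, develops a time-averaged joint density that is uniform on the sample. The same holds for packets released from a small trap.

\begin{corollary}
Fix $0<\theta<L$ and a segment of $\lfloor\theta\xi_1\rfloor$ sites. Start from a symmetrized product of two standing waves of the clean segment, with energies in $[-1,1]$ whose sum lies in $[-|U|,|U|]$. Let $m_2(t)$ be the variance of the normalized particle density. Averaged over disorder and over these initial states,
\begin{equation}
\liminf_{\tau\to\infty}\liminf_{W\to0}\frac{\langle\overline{m_2}\rangle}{\xi_1^2}\ge\frac{L^2}{24},
\qquad\text{whereas}\quad m_2(0)\le\frac{\theta^2\xi_1^2}4 .
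\end{equation}
\end{corollary}

Here $L$ can be arbitrarily large and $\theta$ arbitrarily small. The range (\ref{regime}) includes $|U|\ll W$, where $U^2\xi_1\to0$ and the random phase estimate predicts no enhancement. It reaches down to the numerically observed scale $|U|\xi_1\sim1$ \cite{vO,TAEF}, up to an arbitrarily small power.

We begin the proof with some notation. The sublattice transformation lets us take $U>0$. Put $u=NU$, so that both $u$ and $1/U$ exceed a positive power of $N$. Define $k_\alpha=\pi\alpha/N$, $n=N-\alpha-\beta$ and $d=\beta-\alpha$. Without disorder the energy of $s$ is
\begin{equation}\label{E0}
E_s^0=4\sin\frac{\pi n}{2N}\cos\frac{\pi d}{2N}.
\end{equation}
For large $M'$ and small $\delta$, let $J$ be the set of integers in $[u/M',M'u]$, and let
\begin{equation}
\I=\{s:\ \delta N\le\alpha\le(\tfrac12-\delta)N,\ |n|\in J\},\qquad |\I|\simeq(1-4\delta)N|J| .
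\end{equation}
We write $p$ for the projector onto $\I$, and $\|\cdot\|_1$, $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms. Constants $C$ never depend on $N$.

We first need the structure of single particle states. The solution at energy $2\cos k$ that vanishes at $j=0$ is $\im(A_je^{ikj})$, where $A_0=1$, $\epsilon_N=0$ and
\begin{equation}\label{rec}
A_j=A_{j-1}+\frac{i\epsilon_j}{2\sin k}\big(A_{j-1}-A_{j-1}^*e^{-2ikj}\big).
\end{equation}
The real-linear map $A_0\mapsto A_j$ has determinant one. At $k=k_\mu$ we call it $\mathcal M_\mu(j/N)$. Define the offset $\ell_\mu$ by $E_\mu=2\cos(k_\mu+\ell_\mu/N)$. Then
\begin{equation}
\psi_\mu(j)=\sqrt{2/N}\,\im\big[a_\mu(j/N)e^{ik_\mu j}\big],
\end{equation}
where the envelope $a_\mu(j/N)$ is a positive multiple of $A_j(k_\mu+\ell_\mu/N)e^{i\ell_\mu j/N}$. Functions of $x=j/N$ are interpolated linearly. An index is called bulk if $k_\mu$ stays in a fixed compact subset of $(0,\pi)$.

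\begin{lemma}\label{L1}
For bulk indices, all moments of the following quantities are bounded uniformly: $\ell_\mu$, $\|a_\mu\|_\infty$, the H\"older norm $\|\mathcal M_\mu\|_{C^{1/3}}$, and
\begin{equation}\label{overlap}
(1+|m|)\Big|\frac1N\sum_jc(j/N)e^{i\pi mj/N}\Big|,\qquad|m|\le N .
\end{equation}
Here $c$ is a product of at most four envelopes or their conjugates, and $j$ runs over any interval.
\end{lemma}

\begin{proof}
By (\ref{rec}), $\arg A_j$ is a martingale with increments $O(N^{-1/2})$, up to a bounded total drift. Sturm oscillation gives $\ell_\mu\le y$ if and only if $y+\arg A_N(k_\mu+y/N)\ge0$. Only bulk $k$ occur, since disorder moves a level by at most $W/2$. Azuma's inequality then gives Gaussian tails for $\ell_\mu$.

The transfer map and its derivative with respect to $Nk$ obey a linear martingale recursion with coefficients $O(N^{-1/2})$. The Burkholder and Gronwall inequalities bound the moments of their maxima, and Kolmogorov's criterion bounds the H\"older norm. Since the determinant is one, the inverse map obeys the same bounds. This controls the normalization of $a_\mu$.

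At fixed wave numbers, the increment of a product of amplitudes is a martingale difference of size $N^{-1/2}$ plus a drift of size $N^{-1}$, in every $L^q$. Summation by parts bounds (\ref{overlap}) for such a product, and likewise for its mixed derivatives in the variables $Nk$. Sobolev's inequality makes the bounds uniform over unit windows of these variables. The window containing the offsets costs a factor $1+\sum|\ell_\mu|$. The sum over windows converges by H\"older's inequality and the Gaussian tails.
\end{proof}

With probability tending to one, all these quantities (with integer $m$) are therefore $N^{o(1)}$ simultaneously. By (\ref{E0}), $\mathcal S$ then has of order $uN$ elements, and all but a fraction $O(\delta+1/M')$ of them lie in $\I$. It suffices to prove the theorem for $\I$ at fixed $M'$, sending $\delta\to0$ before taking the limit in $\tau$.

The separation of two indices is $|\min(\mu,N-\mu)-\min(\mu',N-\mu')|$. For a Brownian motion $B$ we write $B^\circ(x)=B(x)-xB(1)$. Part (i) below extends the single energy limit of Refs.~\onlinecite{KVV,RV} to several energies, by the same method.

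\begin{lemma}\label{L2}
(i) Take finitely many indices with diverging separations, whose wave numbers have limits $k\notin\{0,\pi/2,\pi\}$. The triples $(\ell_\mu,\mathcal M_\mu,a_\mu)$ converge jointly in law, the functions in $C^{1/4}$. The limits are independent given one common Brownian motion $B_0$. Given $B_0$, each $\ell$ is a nondegenerate Gaussian, and
\begin{equation}\label{mark}
a=e^{i\sigma B_0^\circ}\frac{e^{\mathcal G}}{\|e^{\mathcal G}\|_{L^2}},\qquad
\mathcal G=\frac{\sigma}{\sqrt2}(B_1+iB_2^\circ)+\frac{\sigma^2x}2,\qquad\sigma^2=\frac{2L}{\sin^2k}.
\end{equation}
The Wiener law of $(B_1,B_2)$ is weighted here by $\int_0^1|e^{\mathcal G(x)-\mathcal G(1)}|^2dx$. In particular $\E|a(x)|^2=1$ for all $x$.

(ii) Let $s\in\I$, and let $s'\ne s$ be in $\I$ or have indices at bounded distance from those of $s$. If $y_N\to0$, then $\PP(N|E_s-E_{s'}|\le y_N)\to0$ uniformly.
\end{lemma}

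\begin{proof}
(i) Divided by $\sqrt{8L}$, the sums $\sum_{j\le Nx}\epsilon_j$ and $\sum_{j\le Nx}\epsilon_je^{-2ik_\mu j}$ converge to $B_0$ and to standard complex Brownian motions $\mathcal B_\mu$. The cross covariances are geometric sums, which vanish as the separations diverge. The martingale diffusion approximation shows that the functions $A_{Nx}(k_\mu+\ell/N)e^{i\ell x}$ converge jointly to the solutions of
\[
d\mathcal A=i(\ell\,dx+\sigma\,dB_0)\mathcal A-i\sigma\mathcal A^*d\mathcal B_\mu,\qquad\mathcal A(0)=1 .
\]
Lemma~\ref{L1} and variation of constants give convergence in $C^{1/4}$, locally uniformly in $\ell$. At fixed $\ell$, It\^o's formula yields
\[
\log\mathcal A=\frac\sigma{\sqrt2}(B_1+iB_2)+\frac{\sigma^2x}2+i(\ell x+\sigma B_0),
\]
with $B_0,B_1,B_2$ independent. The eigenvalue is the unique root of $\arg\mathcal A(1)=0$, and the Wronskian identity gives $\partial_\ell\arg\mathcal A(1)=\int|\mathcal A|^2/|\mathcal A(1)|^2$. Change variables from $\ell$ to the end phase, and evaluate at end phase zero by continuity. This fixes $\ell=-\sigma B_0(1)-\sigma B_2(1)/\sqrt2$ and produces the stated weight. Finally, $\E|a(x)|^2$ equals the Wiener mean of $|e^{\mathcal G(x)-\mathcal G(1)}|^2$, which is one.

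(ii) If $n$ and $n'$ have opposite signs, the energies differ by order $U$. Otherwise, along a subsequence, there are two cases. In the first, one index has diverging separation from the other three, and its conditionally independent Gaussian offset excludes an atom. In the second, $\alpha'-\alpha$ and $\beta'-\beta$ are constant, say with $\alpha'\ne\alpha$. The two levels are then the roots of $\arg\mathcal A(1)=0$ and $\arg\mathcal A(1)=\pi(\alpha'-\alpha)$ for the same noise, which is independent of the noise of $\beta,\beta'$.

Under $d\mathcal B\to d\mathcal B+tv\,dx$, a root moves with velocity $\sigma\re\int v^*\mathcal A^2/\int|\mathcal A|^2$. The two functions $\mathcal A^2/\int|\mathcal A|^2$ differ, since they wind differently. So the velocities differ for some $v$ in a fixed countable dense set. On each line in direction $v$, a level set of the gap contains only countably many points with nonzero velocity. The gap therefore has no atoms, given the other noises.
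\end{proof}

We now turn to Fock space and measure time in units of $N/U$. The Hamiltonian becomes
\begin{equation}
\mathsf H=D+F^\dagger F,\qquad D|s\rangle=e_s|s\rangle,\quad e_s=NE_s/U,\qquad(F\varphi)_j=\sqrt N\varphi_{j,j}.
\end{equation}
We regard $F\varphi$ as a function on $\{0,\dots,N\}$, with weight $\frac12$ at both ends. This space has the orthonormal basis $\chi_m(j)\propto(-1)^j\cos(\pi mj/N)$, $0\le m\le N$. Note that $\|F\|^2=N$ and $\|F\|_2\le N$. For $\alpha\ne\beta$ the vector $f_s=F|s\rangle$ splits into parts describing particles that move together and in opposite directions:
\begin{equation}
f_s=f_s^++f_s^-,\qquad
f_s^+=-\sqrt{\tfrac2N}(-1)^j\re\big(c_se^{-i\pi|n|x}\big),\qquad
f_s^-=\sqrt{\tfrac2N}\re\big(a_\alpha a_\beta^*e^{-i\pi xd}\big).
\end{equation}
Here $c_s=a_\alpha a_\beta$ for $n>0$, and $c_s=a_\alpha^*a_\beta^*$ for $n<0$.

Cut $J$ into blocks of $2R$ consecutive integers, adjusting its end point if necessary. View $\mathbb C^R$ as the Euclidean space $\mathbb R^{2R}$, and put $y_i=(i-\frac12)/R$. The vectors $v_m=(R^{-1/2}e^{-i\pi my_i})_{i=1}^R$, with $m$ in a block, form an orthonormal basis. Let $g_s=c_sv_{|n|}$, where $c_s$ acts by multiplication at the points $y_i$. Define $\mathsf K$ on $\I$ by
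\begin{equation}\label{K}
\mathsf K_{ss'}=\big(e_s+\|g_s\|^2\big)\delta_{ss'}+g_s^{\sf T}g_{s'}
\end{equation}
if $|n|$ and $|n'|$ lie in the same block, and by $\mathsf K_{ss'}=0$ otherwise. Below, $o(|\I|)$ refers to convergence in probability as $N\to\infty$, then $R\to\infty$, then $\delta\to0$.

\begin{lemma}\label{L3}
Uniformly for bounded $t$, $\|(e^{-i\mathsf Ht}-e^{-i\mathsf Kt})p\|_2^2=o(|\I|)$.
\end{lemma}

\begin{proof}
Call an operator negligible if it is a sum $X_1+X_2$ with $\|X_1\|_1+\|X_2\|_2^2=o(|\I|)$. It suffices to find $S=Sp$ such that $\|S\|\to0$ and $\mathsf H(p+S)-(p+S)\mathsf K$ is negligible. Indeed, Duhamel's formula then makes $X=e^{-i\mathsf Ht}(p+S)-(p+S)e^{-i\mathsf Kt}$ negligible, and $\|X\|_2^2\le\|X\|\|X_1\|_1+\|X\|_2\|X_2\|_2$.

Let $F_\pm$ have columns $f_s^\pm$ for $s\in\I$, and zero columns otherwise. Let $\Delta$ be the diagonal part of $F^\dagger F_-$, and let $Y=F^\dagger F_--\Delta$. Then
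\begin{equation}\label{split}
\mathsf Hp=\mathsf K'+(F-F_+)^\dagger F_++Y,\qquad\mathsf K'=Dp+\Delta+F_+^\dagger F_+ .
\end{equation}
By Lemmas~\ref{L1} and \ref{L2}, $\E\|f_s^+\|^2\to1$, and
\begin{equation}\label{modes}
|\langle\chi_m,f_s^+\rangle|\le\frac{N^{o(1)}}{1+|m-|n||},\qquad
|\langle\chi_m,f_s^-\rangle|\le\frac{N^{o(1)}}{1+|N-m-d|}.
\end{equation}

First compare $\mathsf K'$ with $\mathsf K$, identifying $v_m$ with $-\chi_m$. The coordinates of both $g_s$ and $f_s^+$ along $v_{|n|+l}$ approach $\re\int c_se^{i\pi lx}dx$. Their squared norms, and also $\Delta_{ss}$, approach $\int|c_s|^2$, which is the sum of the squares of these coefficients. The $c_s$ are tight in $C[0,1]$ and have bounded moments. Hence $\E\|g_s-f_s^+\|^2\to0$, except for a vanishing fraction of $s$ near block ends. So $\|\mathsf K'-\mathsf K\|_1=o(|\I|)$.

For the second term in (\ref{split}), let $\Pi$ project onto the modes $m\in J$. By (\ref{modes}), $\|\Pi F_-\|_2^2$ and $\|(1-\Pi)F_+\|_2^2$ are $o(|\I|)$, also in mean. Since $\|\Pi F\|_2^2\le N|J|$, the states of $\I$ almost exhaust this sum rule:
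\[
\E\|\Pi(F-F_+)\|_2^2\le(4\delta+o(1))N|J| .
\]
The modes in $J$ thus contribute $O(\sqrt\delta)|\I|$ to the mean trace norm, with an absolute constant. A mode at distance $l\ge1$ from $J$ has $\|F_+^\dagger\chi_m\|\le N^{1/2+o(1)}\min(1,\sqrt u/l)$ and $\|F^\dagger\chi_m\|\le\sqrt N$. Together these modes contribute at most $N^{1+o(1)}\sqrt u=o(|\I|)$.

It remains to treat $Y$. Fix $\kappa\ll\delta^2$ and divide its rows $s'$ into three classes.

(a) Suppose $|E_{s'}|\le\kappa$ and one orbital has $|E|\ge2-\kappa$. Then both orbitals lie in the range of the projector $p_e$ onto $|h|\ge2-2\kappa$. Let $p_0$ project onto the clean modes with wave number within $\pi\delta/4$ of $0$ or $\pi$. The spectral gap gives $\|(1-p_0)p_e\|\le CW$. Viewing $f_s^-$ as a multiplication operator and using (\ref{modes}),
\[
\|p_ef_s^-p_e\|_2\le\|p_0f_s^-p_0\|_2+CW\|f_s^-\|\le N^{-1/2+o(1)} .
\]
This part of $Y$ therefore has columns of norm $N^{o(1)}$. Its rank is at most $N$, so its trace norm is at most $N^{o(1)}\sqrt{N|\I|}=o(|\I|)$.

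(b) The other rows with $|E_{s'}|\le\kappa$ have bulk indices and $|n'|\le C\sqrt\kappa N$. By Lemma~\ref{L1}, $(1+|d-d'|)Y_{s's}$ has bounded moments. Call an entry resonant if $N|E_s-E_{s'}|\le1/\log N$, and let $P_{s's}$ be the probability of this event. The resonant entries of one column have mean square sum at most $C\sum_{s'}(1+|d-d'|)^{-2}P_{s's}^{1/2}$. Now $P_{s's}\le C(1+N|E_s^0-E_{s'}^0|)^{-4}$, and at fixed $d'$ the spacings of $NE_{s'}^0$ are bounded below. The series thus converges uniformly, and its terms vanish by Lemma~\ref{L2}(ii). So the resonant part is negligible.

On the nonresonant entries we set $S_{s's}=Y_{s's}/(e_s-e_{s'})$, as in the Schrieffer--Wolff transformation \cite{SW}. The sums over $d$ and $n$ are both harmonic, so the absolute row and column sums of this part of $S$ are at most $UN^{o(1)}$. Therefore
\begin{equation}\label{Sbound}
\|S\|\le UN^{o(1)},\qquad\|FS|s\rangle\|\le UN^{o(1)} .
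\end{equation}

(c) On the rows with $|E_{s'}|>\kappa$ we define $S$ by the same formula. Here $|e_{s'}|>\kappa N/U$, while $|e_s|\le CN$. Expanding the denominator in a geometric series gives $\|S\|\le C(U/N)\|F\|\|F_-\|$ and $\|S|s\rangle\|\le C(U/N)\|F\|\|f_s^-\|$. The Schur test and (\ref{modes}) give $\|F_+\|\le N^{1/2+o(1)}$, and hence the same bound for $F_-=Fp-F_+$. So (\ref{Sbound}) holds for this part too.

The commutator $DS-SD$ cancels the part of $Y$ not already shown to be negligible. What is left is $F^\dagger FS-S(\Delta+F_+^\dagger F_+)$. The second term has trace norm $O(\|S\|\,|\I|)$. Since $|\I|$ is of order $UN^2$, the first satisfies
\[
\|F^\dagger FS\|_1\le\|F\|_2\|FS\|_2\le UN^{1+o(1)}\sqrt{|\I|}\le\sqrt UN^{o(1)}|\I|=o(|\I|).\qedhere
\]
\end{proof}

Each block of $\mathsf K$ is a diagonal matrix plus a perturbation of rank $2R$. We next show that its levels become independent. Consider a sequence of blocks with $2\pi|n|/u\to w$. By (\ref{E0}), $e_s/N\simeq\pm w\sin k_\alpha$. Near the energy $N\varepsilon$, each value of $|n|$ supplies levels with density
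\begin{equation}
\varrho(\varepsilon)=\frac1{\pi\sqrt{w^2-\varepsilon^2}},\qquad
\varepsilon\in\Omega_\delta=\{\pm w\sin k:\ \pi\delta\le k\le\tfrac\pi2-\pi\delta\}.
\end{equation}
We draw $\varepsilon$ from $\Omega_\delta$ with density proportional to $\varrho$, independently of the disorder.

\begin{lemma}\label{L4}
As $N\to\infty$, the points $(e_s-N\varepsilon,n,a_\alpha,a_\beta)$ of a block converge in law, jointly with $\varepsilon$. Given $\varepsilon$ and $B_0$, the limit is a Poisson process with intensity $\varrho\,de$ for each of the $2R$ labels $n$. Each point carries two independent envelopes with law (\ref{mark}).
\end{lemma}

\begin{proof}
Call the two triples $(\ell_\mu,\mathcal M_\mu,a_\mu)$ the mark of $s$, and fix a bounded window for $e_s-N\varepsilon$. Integration over $\varepsilon$ gives a first moment bound: the mean number of states in the window having some property is at most $C$ times the largest probability of that property. By Lemma~\ref{L1} we may thus restrict to marks with $|\ell_\mu|+\|\mathcal M_\mu\|_{C^{1/4}}\le C_0$. By Lemma~\ref{L2}(ii), for each fixed $r$, all indices of the states in the window are $r$-separated with probability tending to one.

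Take $s_1,\dots,s_m$ with $r$-separated indices, and put $X_i=N(E_{s_i}-E_{s_i}^0)$. Let $\Theta$ be a bounded Lipschitz function of their marks, supported in the above set. We need the measure $\E[\Theta;X\in dx]$ on the scale $U$, which weak convergence does not resolve. We obtain it by integrating first along $m$ directions in the space of disorder \cite{DLS}.

Write $\epsilon_j=W(\Phi(\omega_j)-\frac12)$, with $\omega_j$ standard normal and $\Phi$ its distribution function. Shift $\omega$ by
\[
V_t(j)=N^{-1/2}\sum_{i=1}^mt_i\cos(2k_{\alpha_i}j)\,\mathbf 1(j\le x_0N).
\]
For a smooth probability density $\varpi$ on a small ball of $t$, and any bounded $\mathcal F$,
\begin{equation}\label{CM}
\E\mathcal F(\omega)=\E\int\varpi(t)\,\mathcal F(\omega+V_t)\,e^{-V_t\cdot\omega-|V_t|^2/2}dt .
\end{equation}
The first two $t$-derivatives of $\epsilon_j$ are $O(1/N)$. Suppose $\Theta\ne0$ somewhere on the ball. Variation of constants and the implicit function theorem then bound the marks, the $X_i$, and their first two derivatives on the whole ball. Moreover,
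\[
\partial_{t_i}NE_\mu=\frac W{\sqrt N}\sum_{j\le x_0N}\Phi'(\omega_j+V_t(j))\big[|a_\mu|^2-\re(a_\mu^2e^{2ik_\mu j})\big]\cos(2k_{\alpha_i}j).
\]
All partial sums of $(\Phi'(\omega_j)-\E\Phi')e^{i\pi lj/N}$, $l\in\mathbb Z$, are at most $N^{2/3}$, outside an event whose probability is smaller than any power of $N$. The shift changes these sums by $O(\sqrt N)$. As the envelopes are H\"older continuous, $\Phi'$ may be replaced by its mean, with error $o(1)$.

For $\mu\ne\alpha_i$ the sum oscillates, and the derivative is $O(r^{-1/4})+o(1)$. For $\mu=\alpha_i$ it is a fixed negative multiple of $\int_0^{x_0}\re a_\mu^2$, up to $o(1)$. This integral is bounded below for a small $x_0=x_0(C_0)$, since $a_\mu(0)$ is positive and bounded below. For $r\ge r(m)$ and a small enough ball, $t\mapsto X$ is therefore a diffeomorphism with uniform bounds. By (\ref{CM}), $\E[\Theta;X\in dx]$ has a uniformly bounded and Lipschitz density, up to a remainder of mass $o(U^m)$.

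The states $s_1,\dots,s_m$ lie in the window when $X$ lies in a box of side $O(U)$ at the point $x_i=UN\varepsilon-NE_{s_i}^0$. Only $O(U^{-m})$ tuples contribute, so the mean number of $r(m)$-separated $m$-tuples is bounded. Each state has boundedly many partners at smaller separation. Hence the number of states in the window has bounded moments of all orders. We may therefore discard the tuples that are not $r$-separated, with $r\to\infty$ slowly.

By Lemma~\ref{L2}(i) and the Lipschitz bound, the densities now converge uniformly. At fixed $n$, as $\alpha_i$ varies, $x_i$ runs over a grid of spacing $(1+o(1))U/\varrho$. The sum over tuples is thus a Riemann sum, and it tends to $\varrho^m\E\Theta$ times the product of the window lengths. These are the factorial moments of the stated process, and they determine it.
\end{proof}

The shifts $\|g_s\|^2$ in (\ref{K}) leave this Poisson law unchanged, and we absorb them into $e_s$. As in Ref.~\onlinecite{vO}, the resolvent of a block is expressed through a small matrix:
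\begin{equation}\label{G}
G_{ss'}(z)=\frac{\delta_{ss'}}{e_s-z}-\frac{g_s^{\sf T}T(z)g_{s'}}{(e_s-z)(e_{s'}-z)},\qquad
T=(1+\Xi)^{-1},\qquad\Xi(z)=\sum_s\frac{g_sg_s^{\sf T}}{e_s-z}.
\end{equation}
The distant levels in $\Xi$ need attention. For fixed $c$, the matrix $\sum_n(cv_n)(cv_n)^{\sf T}$ is multiplication by $|c|^2$, whose limiting mean is one. So $\im\Xi(N\varepsilon+iy)\to\pi\varrho$ in probability as $N\to\infty$ and then $y\to\infty$. The mean integral of its trace over all real $\varepsilon$ converges to the matching value $2\pi R(1-4\delta)$. By positivity, the convergence to $\pi\varrho\mathbf 1_{\Omega_\delta}$ holds in $L^1(d\varepsilon\,d\PP)$.

The real part is the Hilbert transform of the imaginary part, and by Kolmogorov's theorem this transform maps $L^1$ continuously into weak $L^1$. Hence $\re\Xi(N\varepsilon+iy)$ converges in probability to the scalar
\[
b=\mathrm{P.V.}\int_{\Omega_\delta}\frac{\varrho(x)\,dx}{x-\varepsilon},
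\]
which tends to zero with $\delta$. The series for $\Xi(N\varepsilon+z)-\Xi(N\varepsilon+iy)$ converges absolutely, with tails controlled by integration over $\varepsilon$. Measuring energies from $N\varepsilon$, we conclude that jointly with the points
\begin{equation}\label{Xi}
\Xi(z)\ \longrightarrow\ b+\lim_{y\to\infty}\sum_{|e_s|\le y}\frac{g_sg_s^{\sf T}}{e_s-z}.
\end{equation}

Equations (\ref{G}) and (\ref{Xi}) define the resolvent of a self-adjoint limit operator with discrete spectrum. The common phase $B_0^\circ$ is removed by an orthogonal map of $\mathbb R^{2R}$, and the remaining law of $c$ is invariant under conjugation. The limit model is stationary under shifts of the energy. It is also stationary under cyclic shifts of $n$, since multiplication by $e^{-i\pi y_i}$ is orthogonal and $v_{n+2R}=-v_n$.

The roughness of $c=a_\alpha a_\beta$ produces a coupling that decays as $1/|n-n'|$. Long tails of the bare matrix elements were noted in Ref.~\onlinecite{PS}. We need to know that multiple scattering cannot cancel them.

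\begin{lemma}\label{L5}
Let $\Lambda$ be a real-linear map into a Hilbert space that depends on finitely many values of a function on $[0,1]$. Put
\[
\|\Lambda\|_*^2=\sum_{l\in\mathbb Z}\frac{\|\Lambda e^{-i\pi lx}\|^2}{1+\pi^2l^2}.
\]
Then $\PP\big(C^{-1}\|\Lambda\|_*\le\|\Lambda c\|\le C\|\Lambda\|_*\big)\to1$ as $C\to\infty$, uniformly in $\Lambda$.
\end{lemma}

\begin{proof}
Pair $\Lambda$ with an independent standard Gaussian vector in its range. A nonnegative Gaussian quadratic form is comparable to its mean with high probability, uniformly in the form. So it suffices to treat real scalar $\Lambda$. A fixed equivalent change of measure and a positive random factor are also harmless. We may thus take $c=\exp[\sigma(B_1+iB_2^\circ)+\sigma^2x]$ under Wiener measure.

Let $\mathcal X$ be the real Hilbert space of $H^1$ functions that are real at both ends. The $e^{-i\pi lx}$ are an orthogonal basis, and $\|\Lambda\|_*$ is the dual norm. There is a piecewise linear $\lambda\in\mathcal X$, of comparable norm, such that for $v\in\mathcal X$
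\begin{equation}\label{rep}
\Lambda(cv)=\lambda(0)v(0)+\re\int\lambda'^*c\,v'\,dx+\re\int\lambda'^*v\,dc .
\end{equation}
Write $c$ as the martingale $e^{\sigma(B_1+iB_2)}$ times $e^{(\sigma^2-i\sigma B_2(1))x}$, and expand the second factor in powers of $x$. It\^o's isometry and the Cauchy--Schwarz inequality give $\E|\int f\,dc|\le C\|f\|_{L^2}$ for deterministic $f$. Hence $\E|\Lambda(cv)|\le C\|\Lambda\|_*\|v\|_{H^1}$. This proves the upper bound and extends (\ref{rep}) to all $\lambda\in\mathcal X$.

Suppose the lower bound fails. Then there are $\Lambda_i$ of norm one and $y_i\to0$ such that the events $\mathcal E_i=\{|\Lambda_ic|\le y_i\}$ have probability at least $p_1>0$. We claim that for every bounded deterministic sequence $v_i\in\mathcal X$ and every $y>0$,
\begin{equation}\label{line}
\PP\big(\mathcal E_i,\ |\Lambda_i(cv_i)|\ge y\big)\to0 .
\end{equation}
We may assume $v_i(0)=0$. Replacing $c$ by $c(1+tv_i)$, $|t|\le t_0$, shifts $\log c$ by a Cameron--Martin vector of norm $O(t_0)$. It therefore changes probabilities by $O(t_0)$. Since $\Lambda_i(c+tcv_i)$ is linear in $t$, averaging over $t$ bounds the probability in (\ref{line}) by
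\[
Ct_0+\PP\big(t_0|\Lambda_i(cv_i^2)|\ge y/2\big)+\frac{2y_i}{yt_0}.
\]
Let $i\to\infty$ and then $t_0\to0$ to obtain the claim.

Along a subsequence, $\lambda_i\to\lambda$ weakly and $|\lambda_i'-\lambda'|^2dx$ converges to a measure $\mathfrak m$. Suppose $\mathfrak m\ne0$. For continuous $f$, choose $v_i$ vanishing at both ends with $v_i'=(\lambda_i'-\lambda')f+\text{const}$. The constant tends to zero and $v_i\to0$ uniformly. By (\ref{rep}), $\Lambda_i(cv_i)\to\re\int cf\,d\mathfrak m$ in probability. As $c$ never vanishes, one of finitely many such limits exceeds a fixed $y$ with probability above $1-p_1/2$. This contradicts (\ref{line}).

Suppose $\mathfrak m=0$. Then $\Lambda_i$ converges in norm to some $\Lambda\ne0$. By (\ref{line}), with probability at least $p_1$, $\Lambda(cv)=0$ for all $v$ in a countable dense set. Up to null sets this event is invariant under Cameron--Martin shifts, which multiply $c$ by elements of $\mathcal X$. By the Gaussian zero-one law \cite{Bogachev} it has probability one. Taking means gives $\Lambda(v\,\E c)=0$ for all $v$. Since $\E c$ is smooth and positive, $\Lambda=0$, again a contradiction.
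\end{proof}

We can now prove ergodicity of the limit model. Let $Q$ be diagonal, with entries given by a bounded real function $q(|a_\alpha|,|a_\beta|)$ of mean zero. Put $\eta=1/(2\tau)$ and $G=G(i\eta)$. Stationarity in energy gives
\begin{equation}\label{C}
\mathcal C(\eta):=\frac\eta{2\pi\varrho R}\,\E\tr(QGQG^\dagger)=\int\frac{4\eta^2}{4\eta^2+\omega^2}\,\nu(d\omega).
\end{equation}
Here $2\varrho R\,\nu$ is the mean distribution, per unit energy, of the differences of two eigenvalues, weighted by the squared matrix elements of $Q$. Its mass is at most $2\varrho R\|q\|_\infty^2$.

The Mecke formula \cite{LP} states that a mean sum over Poisson points equals an integral over one point added to an independent copy of the process. We call that point the probe $s$, and the copy the environment. Let the probe have energy $e$ and vector $g=cv_n$. From now on $T$ and $G'$ are the $T$-matrix and resolvent of the environment at $i\eta$. Define the vector $\Psi_g$, which is linear in $g$, and set
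\[
\Psi_g(s')=\frac{g_{s'}^{\sf T}Tg}{e_{s'}-i\eta},\qquad Z=1+\|\Psi_g\|^2,\qquad\hat\Psi=\frac{|s\rangle-\Psi_g}{\sqrt Z}.
\]
The Schur complement formula yields
\begin{equation}\label{probe}
G_{ss}=\frac1{e+\re g^{\sf T}Tg-i\eta Z},\qquad G=G'+ZG_{ss}\hat\Psi\hat\Psi^{\sf T}.
\end{equation}
Thus $(\eta/\pi)\|G|s\rangle\|^2de$ is a Cauchy probability law. We draw $e$ from it, $n$ uniformly, and the envelopes from (\ref{mark}). The Mecke formula then gives
\begin{equation}\label{mecke}
\frac\eta{2\pi\varrho R}\E\tr GG^\dagger=1,\qquad
\frac\eta{2\pi\varrho R}\E\sum_s|G_{ss}|^2=\E\frac1Z,\qquad
\mathcal C(\eta)=\E\big[q\,\langle\hat\Psi,Q\hat\Psi\rangle\big].
\end{equation}
The middle expression is the time-averaged survival probability.

We also use the averaging rule behind the Lloyd model \cite{Lloyd,AW15}. The mean of a bounded analytic function of $z$ that is stationary under real shifts is constant, so it equals its value at $i\infty$. For a fixed real unit vector $v$, the function $m(z)=v^{\sf T}T(z)v$ has negative imaginary part and tends to $(1+b+i\pi\varrho)^{-1}$. Apply the rule to $(1+im/y)^{-1}$ and $(1-i/(my))^{-1}$, and let $y\to\infty$. It follows that $m$ and $1/m$ are tight, uniformly in $R$, $\eta$ and $|b|\le\frac12$. In particular the probe energy $e$ is tight.

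\begin{lemma}\label{L6}
Fix $\sigma$ and $\varrho$. As $R\to\infty$ and then $\eta\to0$, both $\E Z^{-1}$ and $\mathcal C(\eta)$ tend to zero, uniformly in $|b|\le\frac12$.
\end{lemma}

\begin{proof}
We first show that $Z\to\infty$ in probability. This is the Simon--Wolff condition for the absence of point spectrum \cite{SimonWolff}, and we obtain it by counting resonances, in the spirit of Refs.~\onlinecite{Levitov,AW13}. Add two probes with labels $n$ and $n+l$, $1\le l\le R$. Put $t_l=g^{\sf T}Tg'$ and $\zeta=\eta^2ZZ'$. Inverting a $2\times2$ matrix and performing two Lorentzian integrals gives
\[
\iint|G_{ss'}|^2de\,de'=\frac{\pi^2|t_l|^2}{\sqrt{[\zeta+(\re t_l)^2][\zeta-(\im t_l)^2]}} .
\]
The first identity in (\ref{mecke}) and the two-point Mecke formula imply
\begin{equation}\label{sumrule}
\pi\eta\varrho\sum_{l=1}^R\E\frac{|t_l|^2}{\sqrt{\zeta(\zeta+|t_l|^2)}}\le1 .
\end{equation}
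Apply Lemma~\ref{L5} to the envelope of $g'$, and then to that of $g$. With probability as close to one as we wish, $|t_l|\ge|g^{\sf T}Tv_n|/(Cl)\ge|v_n^{\sf T}Tv_n|/(C^2l)$. The last numerator is bounded below in probability. Hence $\PP(|t_l|<y/l)\to0$ as $y\to0$, uniformly.

By Lemma~\ref{L5} again, $Z-1$ is comparable in probability to $\mathcal Z_n=\sum_l\|\Psi_{v_{n+l}}\|^2/(1+\pi^2l^2)$, which depends only on the environment. Suppose $Z\not\to\infty$. Then, along a sequence with $R\to\infty$ and $\eta\to0$, the events $\mathcal E_n=\{\mathcal Z_n\le C_1\}$ have probability at least $p_1>0$. Stationarity in $n$ and the Cauchy--Schwarz inequality give
\[
\sum_{l=1}^r\PP(\mathcal E_n\cap\mathcal E_{n+l})\ge\frac{p_1^2r-1}2,\qquad r\le R .
\]
For suitable fixed $C_2$ and $y$, the probabilities $P_l=\PP(Z,Z'\le C_2,\ |t_l|\ge y/l)$ therefore satisfy $\sum_{l\le r}P_l\ge p_1^2r/4-\frac12$. Take $r=\lfloor\min(R,y/(C_2\eta))\rfloor$. By summation by parts, the left side of (\ref{sumrule}) is at least
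\[
\frac{\pi\varrho y}{\sqrt2\,C_2}\sum_{l\le r}\frac{P_l}l\ge\frac{\pi\varrho y}{\sqrt2\,C_2}\Big(\frac{p_1^2}4\log r-C\Big)\to\infty .
\]
This contradiction proves that $Z\to\infty$.

We next show that $\hat\Psi$ is an approximate eigenvector of an operator that does not depend on the probe. Take any sequence $R\to\infty$, $|b|\le\frac12$, and pass to a subsequence along which $\nu$ converges vaguely to some $\nu_\infty$. Introduce a second resolution $\eta_0$. All limits below are taken in the order $R\to\infty$, $\eta\to0$, $\eta_0\to0$. Define
\[
\mathsf L=\eta_0^2\,G(i\eta_0)^\dagger QG(i\eta_0),\qquad\mathcal U=1+2i\eta G,
\]
and let $\mathsf L'$ be the analogue of $\mathsf L$ for the environment. The operator $\mathcal U$ is unitary, being the function $\mathcal U(x)=(x+i\eta)/(x-i\eta)$ of the Hamiltonian. Since $\mathcal UG^\dagger=G$, we have
\begin{equation}\label{phase}
\mathcal U\hat\Psi^*=e^{i\vartheta}\hat\Psi,\qquad e^{i\vartheta}=G_{ss}/G_{ss}^* .
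\end{equation}
The phase $\vartheta$ is uniform, given everything except $e$.

Three estimates are needed. First, by the Mecke formula the mean spectral measure of $\hat\Psi$ is a Lorentzian of width $\eta$. So $-i\eta_0G(i\eta_0)\hat\Psi-\hat\Psi\to0$, and
\begin{equation}\label{one}
\langle\hat\Psi,(\mathsf L-Q)\hat\Psi\rangle\to0 .
\end{equation}
Second, the same formula gives
\[
\E\|[\mathsf L,\mathcal U]\hat\Psi^*\|^2=\int\nu(d\omega)\int\frac{\eta\,dx}{\pi(x^2+\eta^2)}\,
\frac{\eta_0^4\,|\mathcal U(x+\omega)-\mathcal U(x)|^2}{(x^2+\eta_0^2)((x+\omega)^2+\eta_0^2)} .
\]
The inner integral is continuous in $\omega$ and vanishes at $0$ and at infinity. After the first two limits the expression is at most $4\int_{\omega\ne0}\eta_0^2(\omega^2+\eta_0^2)^{-1}d\nu_\infty$. Therefore
\begin{equation}\label{two}
[\mathsf L,\mathcal U]\hat\Psi^*\to0 .
\end{equation}
Third,
\begin{equation}\label{three}
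(\mathsf L-\mathsf L')\hat\Psi\to0,\qquad(\mathsf L-\mathsf L')\hat\Psi^*\to0 .
\end{equation}
To see this, use stationarity to fix the probe at energy zero. All resolvents are then taken at real part $E=-e$, which is tight and has density $(\eta/\pi)\|G(E+i\eta)|s\rangle\|^2$. By (\ref{probe}), $\mathsf L-\mathsf L'$ has rank at most two. It is bounded, and Lipschitz in $E$ with constant $C/\eta_0$. We may thus freeze it on finitely many small intervals of $E$. For a unit vector $v$ independent of $E$, Plancherel's theorem gives
\[
\frac\eta\pi\int|\langle v|G(E\pm i\eta)|s\rangle|^2dE=\langle v,\rho_\pm v\rangle\le\|\rho_++\rho_-\|_2 ,
\]
where $\rho_\pm$ are the forward and backward time averages of $|s\rangle\langle s|$. The sum $\rho_++\rho_-$ has twice the Lorentzian kernel of (\ref{C}). Its squared norm is therefore at most four times the time-averaged survival probability, whose mean is $\E Z^{-1}\to0$. This proves (\ref{three}).

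Combining (\ref{phase}), (\ref{two}) and (\ref{three}) gives $e^{i\vartheta}\mathsf L'\hat\Psi-\mathcal U\mathsf L'\hat\Psi^*\to0$ in mean square. Apply the projector $P_\perp$ onto the complement of $\hat\Psi$. By (\ref{probe}), $P_\perp\mathcal U=P_\perp(1+2i\eta G')$ does not depend on $\vartheta$, and neither do $\hat\Psi$ and $\mathsf L'$. Averaging over $\vartheta$ removes the cross term, so $P_\perp\mathsf L'\hat\Psi\to0$. Together with (\ref{one}), (\ref{three}) and $Z\to\infty$, this shows that in probability
\begin{equation}\label{eigen}
\frac{\|(\mathsf L'-\lambda_g)\Psi_g\|}{\|\Psi_g\|}\to0,\qquad\lambda_g=\langle\hat\Psi,Q\hat\Psi\rangle .
\end{equation}

Finally, draw two independent probe vectors $g,g'$ for the same environment and label. Fix $x<x'$, and let $\mathsf P$ project onto $\mathsf L'>(x+x')/2$. On the event $\{\lambda_g\le x,\ \lambda_{g'}\ge x'\}$, Eq.~(\ref{eigen}) gives $\|\mathsf P\Psi_g\|/\|\Psi_g\|\to0$ and $\|\mathsf P\Psi_{g'}\|/\|\Psi_{g'}\|\to1$. By Lemma~\ref{L5}, however, both ratios are comparable to one number determined by the environment and the label. So this event has vanishing probability. Using a finite grid of $x,x'$, we get $\lambda_g-\lambda_{g'}\to0$. The value of $q$ for the first probe has mean zero and is independent of $\lambda_{g'}$. By (\ref{mecke}), $\mathcal C(\eta)\to0$.
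\end{proof}

We now return to the lattice.

\begin{proof}[Proof of the theorem]
By approximation we may take $\phi$ to be a polynomial with $\iint\phi=0$. Let $Q$ be the diagonal part of $pOp$ in Fock space. Its entries are $q+o(1)$, where
\[
q=\iint\phi(x,y)|a_\alpha(x)|^2|a_\beta(y)|^2dx\,dy .
\]
The limiting mean of $q$ is zero by Lemma~\ref{L2}(i).

The commutator of $O$ with the Hamiltonian $h$ of either particle has norm $O(1/N)$. Up to a weight $C/y^2$, the vector $O|s\rangle$ therefore lies on Fock states whose orbital energies are within $y/N$ of $E_\alpha$ and $E_\beta$. By Lemma~\ref{L1} their index distance from $s$ is tight. In particular $\|(1-p)Op\|_2^2=o(|\I|)$.

Let $O^\flat$ be the mean of $O(t)$ over the short rescaled times $0\le t\le U\log N$. Replacing $O$ by $O^\flat$ changes $\overline O$ by $o(1)$ in norm. On these times the evolution of $\I$ may be replaced by the free one, by Lemma~\ref{L3} and the bound $\E\|\mathsf K-Dp\|_1\le3|\I|$. The free average suppresses each off-diagonal element by a factor $C/(N|E_s-E_{s'}|\log N)$. By Lemma~\ref{L2}(ii), $\|O^\flat p-Q\|_2^2=o(|\I|)$. A second use of Lemma~\ref{L3} gives
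\[
\|\overline Op\|_2^2=\frac\eta\pi\int\tr\big[QG(E+i\eta)QG(E+i\eta)^\dagger\big]dE+o(|\I|),
\]
where $G$ is the resolvent of $\mathsf K$. The error is bounded by $C|\I|$, so it is also small in mean.

For each block the integrand converges in law, by Lemma~\ref{L4}, (\ref{G}) and (\ref{Xi}). It is dominated by $\|\phi\|_\infty^2(\eta/\pi)\tr GG^\dagger$. The integral of $(\eta/\pi)\tr GG^\dagger$ over all $E$ is the dimension of the block, which by (\ref{mecke}) matches the mean of its limit on $\Omega_\delta$. So the integrand is uniformly integrable, and energies outside $N\Omega_\delta$ contribute nothing.

Up to vanishing errors, $\E\|\overline Op\|_2^2/|\I|$ is thus the average of $\mathcal C(\eta)$ over $w$ and $\varepsilon$. At fixed $w$ and $\varepsilon$ the parameters $\sigma$ and $\varrho$ are fixed, and $|b|\le\frac12$ for small $\delta$. Lemma~\ref{L6} and bounded convergence prove (\ref{main}).

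The same argument with $\sum_s|G_{ss}|^2$ identifies the survival probability with the average of $\E Z^{-1}$, which vanishes as $\tau\to\infty$. The limit $\tau\to0$ follows from Lemma~\ref{L3} and $\|(e^{-i\mathsf Kt}-e^{-iDt})p\|_2^2\le2t\|\mathsf K-Dp\|_1$.
\end{proof}

\begin{proof}[Proof of the corollary]
A standing wave $\chi$ of energy $E=2\cos k$ satisfies $\|(h-E)\chi\|\le CN^{-1/2}$. Its weight on orbitals with $|E_\alpha|>\frac32$ is therefore $O(1/N)$. On bulk orbitals, Lemma~\ref{L1} gives $\E|\langle\psi_\alpha,\chi\rangle|^2\le C(1+N|k_\alpha-k|)^{-2}$. So the mean weight on $|E_\alpha-E|>U/2$ is $O(1/u)$, and the initial states lie asymptotically in the span of the shell with $M=2$, $E_*=\frac32$.

These states are orthonormal and their number is of order $uN$. By Bessel's inequality, (\ref{main}) holds for them too. If $j,k$ are the two coordinates, $m_2(t)$ is at least the expectation of $(j-k)^2/4$. Take $\phi=(x-y)^2$, whose integral is $\frac16$.
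\end{proof}

In conclusion, we have proved that a constant Hubbard interaction carries two particles across any prescribed number of localization lengths in the weakly disordered Anderson chain. Near the band center the initial Fock state empties on the time scale $\xi_1/|U|$, and the pair becomes uniformly distributed over the sample. This establishes, in the regime (\ref{regime}), the link between spreading in Fock space and in real space proposed in Ref.~\onlinecite{ILF}. The effective couplings decay as the inverse momentum mismatch, which is the critical power. This suggests an explanation for the intermediate level statistics reported in Refs.~\onlinecite{ILF,WPP}, although we have not derived them.

The proof treats samples with $N/\xi_1$ fixed but arbitrary, and gives no rate in $\tau$. It does not address interactions of order one, the decay rate of eigenfunctions on the infinite chain, or the law $m_2\sim t^{1/2}$. The limit model (\ref{G}), (\ref{Xi}) offers a simpler setting in which to study that exponent.

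\end{document}
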